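\documentclass{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\dfn}[1]{\emph{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Positive Einstein manifolds can be arbitrarily small}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct closed, simply connected $7$-manifolds with $\Ric=6g$ and arbitrarily small diameter. They carry a nearly parallel $\Gtwo$-structure, hence a real Killing spinor, and have finite isometry group. The starting point is an invariant half-flat structure on the Iwasawa manifold, together with structure equations that satisfy the nearly parallel condition but violate the Jacobi identity. The violation is absorbed by gluing in families of Atiyah--Hitchin manifolds. This disproves the diameter bound conjectured by Collins, Jafferis, Vafa, Xu and Yau.
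\end{abstract}

\vskip5pt\centerline{\small\textbf{MSC classification}: Primary 53C25;
Secondary 53C29, 53C27, 17B30}\vskip15pt

\section*{Introduction}

In \cite{ContiSalamon}, Conti and Salamon described the hypersurfaces of Calabi--Yau threefolds by means of \dfn{hypo} structures, or equivalently generalized Killing spinors in dimension five. Half-flat and cocalibrated structures play the same role in dimensions six and seven. The most rigid case is that of a real Killing spinor, when the ambient manifold is a cone. In dimension seven this amounts to a \dfn{nearly parallel} $\Gtwo$-structure, namely a positive $3$-form $\varphi$ such that
\[d\varphi=4\,{*\varphi}.\]
The underlying metric then satisfies $\Ric=6g$, and the holonomy of its cone is contained in $\Spin(7)$ (see \cite{Bar,FKMS}).

Left-invariant structures turn these equations into algebra. Conti, Fern\'andez and Santisteban \cite{CFS} classified the solvable Lie algebras with a hypo structure, and found that they are scarce. Conti \cite{Conti} showed that the non-flat Calabi--Yau metrics obtained from nilpotent ones cannot be completed. For Killing spinors the method fails altogether, since a solvable Lie group has no invariant metric of positive Ricci curvature. The compact simply connected nearly parallel manifolds known to us come from Sasakian geometry or from actions of compact groups \cite{FKMS,SalamonSinghal}, and they all have continuous symmetries.

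Nilmanifolds do have one feature that is missing from these examples: they can be very small compared with their curvature radius. Myers' theorem bounds the diameter of an Einstein manifold with $\Ric=(n-1)g$ from above, and it is natural to ask for a bound from below. Collins, Jafferis, Vafa, Xu and Yau \cite{CJVXY} conjectured that a positive lower bound exists in each dimension, on the evidence of Sasaki--Einstein manifolds and quotients of spheres. In dimension seven this is the problem of \emph{scale separation} for Freund--Rubin solutions of supergravity. As far as we know, no sequence of such manifolds with diameter tending to zero was known in any dimension.

There is a proposal to the contrary in the physics literature. Starting from the vacua of \cite{DGKT} and their duals on the Iwasawa manifold \cite{Caviezel}, Cribiori, Junghans, Van Hemelryck, Van Riet and Wrase \cite{Cribiori} argued that certain type IIA solutions with orientifold planes should lift to small Einstein $7$-manifolds. Van Hemelryck \cite{VanHemelryck} studied the corresponding nearly parallel structure perturbatively; the resulting space is singular along the orientifold planes. The structure equations and the scaling that we use come from these works. The idea that an orientifold plane should be replaced by an Atiyah--Hitchin manifold is also due to physicists (see \cite{Sen}). Foscolo \cite{Foscolo} implemented it for K3 surfaces, and Li \cite{Li} proposed it for holonomy $\Gtwo$.

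\medskip
In this paper we prove that smooth solutions exist. For every small $L>0$ we construct a closed, simply connected, nearly parallel $\Gtwo$-manifold with
\[\Ric=6g,\qquad \diam\simeq L,\qquad \vol\simeq L^{12},\]
and with no Killing fields (Theorem~\ref{thm:main}). Here $\simeq$ means that the ratio lies between two positive constants independent of $L$. Outside a small set, the manifold is finitely covered by an open subset of an iterated torus bundle, with the following sizes:
\[\begin{array}{l|ccc|}
 & \text{base }T^4 & \text{Iwasawa fibre }T^2 & \text{last fibre }S^1\\
 \hline
 \text{length} & L & L^2 & L^4\\
 \hline
\end{array}\]

We begin with structure equations on $\R^7$ that solve the nearly parallel condition, although $d^2\neq0$ (Lemma~\ref{lemma:algebra}). The first six equations define the Iwasawa manifold $B$. The seventh can be realized approximately by a circle bundle on the complement of a three-dimensional submanifold $S\subset B$. We choose a finite group acting on $B$ in such a way that $S$ is a \emph{disjoint} union of fixed sets of involutions, and all other nontrivial elements act freely (Propositions~\ref{prop:action} and~\ref{prop:bundle}). The quotient of the bundle can then be closed up smoothly by Atiyah--Hitchin manifolds (Proposition~\ref{prop:approx}).

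To correct the resulting structure we prove an estimate for the Hodge Laplacian that holds across all the scales (Proposition~\ref{prop:estimate}). It implies that the low spectrum of $*d$ is governed by a $7\times7$ matrix (Proposition~\ref{prop:spectrum}). The relevant eigenvalue does not occur in this matrix, and a contraction argument concludes the proof.

\section{Structure equations without the Jacobi identity}
\label{sec:algebra}

Write $e^{ij}=e^i\wedge e^j$, and so on. We use the standard forms of an $\SU(2)$-structure,
\[\omega_1=e^{12}+e^{34},\qquad \omega_2=e^{13}+e^{42},\qquad \omega_3=e^{14}+e^{23}.\]
A coframe $e^1,\dotsc,e^7$ defines a $\Gtwo$-structure, for which it is orthonormal, by
\begin{equation}\label{eqn:phi}
\begin{aligned}
\varphi&=e^5\wedge\omega_1+e^6\wedge\omega_2+e^7\wedge\omega_3-e^{567},\\
\Theta&=e^{1234}-e^{67}\wedge\omega_1-e^{75}\wedge\omega_2-e^{56}\wedge\omega_3.
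\end{aligned}
\end{equation}
Here $\Theta=\Theta(\varphi)$ is the Hodge dual of $\varphi$ for the metric and orientation that $\varphi$ induces. We need the following facts (see \cite{Bryant} and \cite[Section 10.3]{Joyce}).
\begin{itemize}
\item Every $2$-form splits orthogonally as $\beta=\beta_7+\beta_{14}$, with $*(\beta\wedge\varphi)=2\beta_7-\beta_{14}$. If $\tau$ is a $1$-form, then $*(\tau\wedge\Theta)\in\Lambda^2_7$ and $\abs{\tau\wedge\Theta}^2=3\abs{\tau}^2$.
\item If $d\varphi=\tau_0\Theta+3\tau\wedge\varphi$, then $d\Theta=4\tau\wedge\Theta+\tau_2\wedge\varphi$ for some $\tau_2\in\Lambda^2_{14}$.
\item The derivative of the map $\Theta$ at $\varphi$ has the form
\begin{equation}\label{eqn:derivative}
a\mapsto-{*a}+f(a)\Theta+\gamma(a)\wedge\varphi,
\end{equation}
where the scalar $f(a)$ and the $1$-form $\gamma(a)$ are linear in $a$.
\end{itemize}

Let $d_0$ be the antiderivation of $\Lambda^*\R^7$ whose values on $e^1,\dotsc,e^7$ are
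\begin{equation}\label{eqn:structure}
(0,\,0,\,0,\,0,\,4\omega_1,\,4\omega_2,\,-6\omega_3-10e^{56}).
\end{equation}
The first six entries define the Iwasawa Lie algebra, on which $\varphi$ induces a half-flat structure. The seventh does not extend it to a Lie algebra, because
\[d_0^2e^7=-40(\omega_1\wedge e^6-\omega_2\wedge e^5).\]

Set $I=\{12,34,13,42\}$. For each $ab\in I$ we rearrange the coframe as follows:
\[\begin{array}{c|ccc|ccc|}
ab & f^1&f^2&f^3&\eta^1&\eta^2&\eta^3\\
\hline
12 & e^1&e^2&e^6& e^4&e^3&e^5\\
34 & e^3&e^4&e^6& -e^2&-e^1&e^5\\
13 & e^1&e^3&-e^5& e^4&-e^2&e^6\\
42 & e^4&e^2&-e^5& -e^1&e^3&e^6\\
\hline
\end{array}\]
In each case, summing over cyclic permutations $(i,j,k)$ of $(1,2,3)$,
\begin{equation}\label{eqn:split}
\varphi=\sum\eta^i\wedge(e^7\wedge f^i+f^{jk})-\eta^{123}.
\end{equation}
Thus the map that reverses $f^1,f^2,f^3,e^7$ and fixes the $\eta^i$ preserves $\varphi$. These four maps generate a group $G\cong\Z_2^3$, which commutes with $d_0$.

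\begin{lemma}
\label{lemma:algebra}
There are no nonzero $G$-invariant forms of degree $1$ or $5$. The invariant $3$-forms are spanned by the seven monomials of $\varphi$, and the eigenvalues of $*d_0$ on this space are $16,4,0,0,0,-10,-10$. Moreover
\[d_0\varphi=4\Theta,\qquad d_0\Theta=0.\]
\end{lemma}
\begin{proof}
The $e^i$ transform by the seven nontrivial characters of $G$. This determines the invariant forms, and shows that $d_0\Theta=0$. Put $\phi_0=-e^{567}$. Then
\begin{gather*}
*d_0\phi_0=4(e^{512}+e^{534}+e^{613}+e^{642})-6(e^{714}+e^{723}),\\
*d_0e^{512}=*d_0e^{534}=*d_0e^{613}=*d_0e^{642}=4\phi_0,\\
*d_0e^{714}=-6\phi_0+10e^{723},\qquad *d_0e^{723}=-6\phi_0+10e^{714}.
\end{gather*}
Adding up gives $*d_0\varphi=4\varphi$. Differences of the four forms in the second line lie in the kernel, and $e^{714}-e^{723}$ has eigenvalue $-10$. On the orthogonal complement of these forms the characteristic polynomial is
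\[x^3-10x^2-136x+640=(x-4)(x-16)(x+10).\qedhere\]
\end{proof}

The next lemma will be used at the very end, to remove an auxiliary $1$-form.
\begin{lemma}
\label{lemma:tau}
Let $\varphi$ be a $\Gtwo$-structure on a closed manifold with $d\varphi=4\Theta+3\tau\wedge\varphi$. Then
\[\int\tau\wedge d\tau\wedge\Theta=-2\int\abs{\tau}^2,\qquad \int\abs{d\tau}^2=12\int\abs{\tau}^2.\]
\end{lemma}
\begin{proof}
Differentiating gives $4\tau\wedge\Theta+(4\tau_2+3d\tau)\wedge\varphi=0$, so $*(d\tau)_7=-\frac23\tau\wedge\Theta$. Hence $\abs{(d\tau)_7}^2=\frac43\abs{\tau}^2$, and the first identity follows. By Stokes' theorem,
\[\int\left(2\abs{(d\tau)_7}^2-\abs{(d\tau)_{14}}^2\right)=\int d\tau\wedge d\tau\wedge\varphi=\int\tau\wedge d\tau\wedge d\varphi=-8\int\abs{\tau}^2,\]
which gives the second.
\end{proof}

\section{A circle bundle over the Iwasawa manifold}
\label{sec:bundle}

Consider the commuting involutions of $T^4=\R^4/\Z^4$ given by
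\begin{align*}
\sigma_{12}(x)&=(-x_1,-x_2,x_3,x_4),&
\sigma_{34}(x)&=(x_1,x_2,\tfrac12-x_3,-x_4),\\
\sigma_{13}(x)&=(\tfrac12-x_1,x_2,-x_3,x_4),&
\sigma_{42}(x)&=(x_1,\tfrac12-x_2,x_3,\tfrac12-x_4).
\end{align*}
They generate a group $\Gamma\cong\Z_2^4$. The fixed set $D_{ab}$ of $\sigma_{ab}$ consists of four tori of the form $\{(x_a,x_b)=(c_a,c_b)\}$, and $D_{12}\cup D_{34}$ is disjoint from $D_{13}\cup D_{42}$. Near each of these tori, let $2\pi\nu_{ab}$ be the polar angle in the plane $(x_a-c_a,x_b-c_b)$. Write $dx_{ab}=dx_a\wedge dx_b$.

Let $\beta_{ab}$ be the Hodge dual, on the $(x_a,x_b)$-torus, of the differential of the Green function with poles at these four points. We normalize it so that $d\beta_{ab}=4\,dx_{ab}$ away from $D_{ab}$, and $\beta_{ab}+d\nu_{ab}$ is smooth across $D_{ab}$. The group $\Gamma$ acts on $\beta_{ab}$ and $dx_{ab}$ by the same signs.

Take the trivial circle bundle over $T^4\setminus(D_{12}\cup D_{34})$, with fibre coordinate $s_5\in\R/\Z$. Extend it over $T^4$ by declaring that $s_5-\nu_{12}$ is a fibre coordinate near $D_{12}$, that $s_5-\nu_{34}$ is one near $D_{34}$, and that $s_5-\nu_{12}-\nu_{34}$ is one near their intersection. Define a second bundle, with coordinate $s_6$, in the same way from $D_{13}$ and $D_{42}$. Let $B$ be the fibre product. The forms
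\[\alpha_5=ds_5+\beta_{12}+\beta_{34},\qquad \alpha_6=ds_6+\beta_{13}+\beta_{42}\]
are smooth on $B$, and
\[d\alpha_5=4(dx_{12}+dx_{34}),\qquad d\alpha_6=4(dx_{13}+dx_{42}).\]
So $B$ is a compact quotient of the complex Heisenberg group.

We lift the involutions to $B$, and introduce angles $t_{ab}$, by the following table:
\[\begin{array}{c|c|c|}
ab & \sigma_{ab}(s_5,s_6) & t_{ab}\\
\hline
12 & (s_5+\frac12,\,-s_6) & s_6\\
34 & (s_5+\frac12,\,\frac12-s_6) & s_6-\frac14\\
13 & (-s_5,\,s_6+\frac12) & -s_5\\
42 & (\frac12-s_5,\,s_6+\frac12) & -s_5-\frac14\\
\hline
\end{array}\]
The angle $t_{ab}$ is smooth over a neighbourhood of $D_{ab}$, and $\sigma_{ab}$ reverses it. Let $S_{ab}\subset B$ be the set of points over $D_{ab}$ with $t_{ab}\in\frac12\Z$. Put $S=\bigcup S_{ab}$ and $B^\circ=B\setminus S$.

\begin{proposition}
\label{prop:action}
These formulae define a smooth action of $\Gamma$ on $B$. The fixed set of $\sigma_{ab}$ is $S_{ab}$, and the other nontrivial elements act freely. In particular the $S_{ab}$ are disjoint, and $\Gamma$ acts freely on $B^\circ$.
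\end{proposition}
\begin{proof}
The lifts commute and have order two. Each of them acts on $s_5,\nu_{12},\nu_{34}$ by a common sign and by shifts in $\frac12\Z$, and likewise on $s_6,\nu_{13},\nu_{42}$. Hence they extend smoothly. The map $\sigma_{12}$ shifts both $s_5$ and $\nu_{12}$ by $\frac12$, so it acts trivially on the first circle over $D_{12}$. Its fixed set is therefore $S_{12}$, and the other generators are similar.

A product of generators involving one of $\sigma_{12},\sigma_{34}$ and one of $\sigma_{13},\sigma_{42}$ shifts some $x_i$ by $\frac12$. The element $\sigma_{12}\sigma_{34}$ can have fixed points only over $D_{12}\cap D_{34}$, where it shifts the fibre coordinate $s_6$ by $\frac12$. The same argument applies to $\sigma_{13}\sigma_{42}$.
\end{proof}

We call a form or a cohomology class \dfn{odd} if every $\sigma_{ab}$ reverses its sign. We co-orient $S_{ab}$ by $dx_{ab}\wedge dt_{ab}$, which is odd.

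Fix a closed $2$-form $\mu$ on $\R^2\times\R/\Z$, with coordinates $(u,t)$, defined away from the points $(0,0)$ and $(0,\frac12)$, with these properties:
\begin{itemize}
\item on the punctured balls of radius $\frac1{10}$ about these points, $\mu$ is the pull-back of $-\frac1\pi\vol_{S^2}$, so it has flux $-4$;
\item for $\abs{u}\geq1$, $\mu=-8\,d\nu\wedge dt$, where $2\pi\nu$ is the polar angle of $u$;
\item $\mu$ is invariant under $t\mapsto t+\frac12$, and changes sign under the reflection of any coordinate.
\end{itemize}
Such a form exists because the fluxes agree: the first two properties are arranged by adding exact forms, and the third by averaging.

Let $L>0$ be small. Over a neighbourhood of each component of $D_{ab}$ define
\[\Pi=\left(\frac{x_a-c_a}L,\ \frac{x_b-c_b}L,\ t_{ab}\right).\]
Given real numbers $N_1,N_2$, put
\begin{equation}\label{eqn:F}
F=-8\,ds_5\wedge ds_6+\sum\Pi^*(\mu+8\,d\nu\wedge dt)+N_1dx_{14}+N_2dx_{23}.
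\end{equation}
The sum runs over the components of all the $D_{ab}$, and each term is extended by zero. The first term of $F$ is singular along $D_{ab}$, with singular part $-8\,d\nu_{ab}\wedge dt_{ab}$, and this is cancelled by the sum. Thus $F$ is a smooth, closed, odd form on $B^\circ$, with flux $-4$ through the spheres linking $S$.

\begin{proposition}
\label{prop:bundle}
For every small $L$ there are $N_1,N_2=-\frac{24}5L^{-2}+O(1)$ and a principal $\R/\Z$-bundle $P'\to B^\circ$ with the following properties. The action of $\Gamma$ lifts to $P'$, with each $\sigma_{ab}$ reversing the circle action, and $P'$ has an odd connection form $\theta'$ with $d\theta'=\frac12F$.
\end{proposition}
\begin{proof}
Bundles with such an action are the same as $\mathrm{O}(2)$-bundles on $B^\circ/\Gamma$ with a prescribed orientation character. They are classified by $H^2(B^\circ/\Gamma;\Z')$, where $\Z'$ is the local system on which each $\sigma_{ab}$ acts by $-1$. By Poincar\'e duality, an odd co-oriented integral cycle of codimension two in $B^\circ$ defines such a class.

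Let $C_0$ be the set $\{s_5,s_6\in\frac12\Z\}$, co-oriented by $ds_5\wedge ds_6$. Its boundary in $B$ lies over the $D_{ab}$ and has multiplicity two. It is situated at $t_{ab}\in\frac12\Z$ for $ab=12,13$, and at $t_{ab}\in\frac14+\frac12\Z$ for $ab=34,42$. For the last two indices, let $C_{ab}$ be the preimage of $D_{ab}$, cut along $t_{ab}\in\frac14\Z$ and co-oriented by $\sin(4\pi t_{ab})\,dx_{ab}$. Viewed as a current, $C_{ab}$ has differential $2$ along $t_{ab}\in\frac12\Z$ and $-2$ along $t_{ab}\in\frac14+\frac12\Z$. So the odd chain $C_0+C_{34}+C_{42}$ has differential $2S$. Its negative defines a class $c$ of degree $-2$ on the linking spheres.

The real class $c-\frac12[F]$ vanishes on the linking spheres, so it comes from a unique class on $B$, which is odd. By Nomizu's theorem \cite{Nomizu}, this class is represented by an odd left-invariant form. The odd left-invariant $2$-forms are spanned by $dx_{14}$, $dx_{23}$ and $\alpha_5\wedge\alpha_6$, and only combinations of the first two are closed. Hence $c=\frac12[F]$ for suitable $N_1,N_2$.

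Summing a coordinate torus over $\Gamma$, with signs, gives odd cycles dual to $16\,dx_{14}$ and $16\,dx_{23}$. Adding these to $c$, we can change each $N_i$ by any multiple of $32$, and so bring it within $32$ of the required value. Finally, any odd connection can be corrected by an odd $1$-form so that its curvature is $\frac12F$.
\end{proof}

We let $P$ be the square of $P'$. Its connection form $\theta$ satisfies $d\theta=F$.

\section{Approximate solutions}
\label{sec:approx}

From now on $C$ and $c$ denote positive constants independent of $L$. Put $R=\frac54L^4$, and define a coframe on $P$ by
\[e^i=L\,dx_i\quad(1\leq i\leq4),\qquad e^5=L^2\alpha_5,\qquad e^6=L^2\alpha_6,\qquad e^7=R\,\theta.\]
The group $\Gamma$ acts on this coframe through a surjection onto $G$. So \eqref{eqn:phi} defines a $\Gtwo$-structure $\varphi^{\rm out}$ on $P/\Gamma$.

Let $\rho$ be the distance from $S$ in $B$, for the metric defined by $e^1,\dotsc,e^6$; note that $\rho\leq CL$. For a tensor $T$ and a positive function $w$, the notation $T=O(w)$ will mean that
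\[\rho^l\abs{\nabla^lT}\leq C_lw\qquad\text{for all }l\geq0.\]
Set
\[\kappa=\frac{L^4}\rho+L^2.\]

\begin{lemma}
\label{lemma:structure}
On the set $\rho\geq L^4$ we have $de^i=d_0e^i$ for $i\leq6$, and
\[de^7=d_0e^7+O(\kappa/\rho).\]
\end{lemma}
\begin{proof}
The first claim is immediate. Let $r_{ab}$ be the distance from $D_{ab}$ in $(T^4,L^2dx^2)$. Then
\[L^2ds_5=e^5-L^2(\beta_{12}+\beta_{34}),\]
and similarly for $s_6$, where $\abs{\nabla^l\beta_{ab}}\leq C_lr_{ab}^{-1-l}$. Also
\[R(N_1dx_{14}+N_2dx_{23})=-6\omega_3+O(L^2).\]
Where all $r_{ab}\geq L^2$, the sum in \eqref{eqn:F} vanishes and $\min r_{ab}\simeq\rho$. There we obtain $RF=-10e^{56}-6\omega_3+O(L^2/\rho)$.

Elsewhere $\rho\leq CL^2$. After the singular terms are cancelled, $RF$ is a sum of terms $R\,\Pi^*\mu=O(L^4/\rho^2)$ and of terms that are $O(1)$. Since $1\leq CL^2/\rho$, the estimate follows.
\end{proof}

We now recall the Atiyah--Hitchin manifold $X$ (see \cite{AtiyahHitchin,GibbonsManton} and \cite[Section 3]{Foscolo}). Let
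\[\mathcal H=\{(y,w)\in\R^3\times S^2\mid y\neq0,\ w\perp y\}.\]
This is a circle bundle over $\R^3\setminus\{0\}$, and we orient the fibres so that it has degree $-2$. It carries the natural action of $\SO(3)$ and the commuting involution $\iota(y,w)=(-y,w)$, which reverses the fibres. Its square $\mathcal H^2$ has an invariant connection $\theta_0$ with curvature $-\frac1\pi\vol_{S^2}$.

The manifold $X$ is complete and hyperk\"ahler, and $\SO(3)$ acts on it isometrically, rotating the K\"ahler forms $\omega^X_i$. Outside a compact set it is equivariantly identified with $\mathcal H^2/\iota$. We scale $X$ so that the fibres have asymptotic length $R$. Then, up to exponentially small terms,
\begin{equation}\label{eqn:AH}
\omega_i^X=R\,\theta_0\wedge dy_i+\Bigl(1-\frac R{\pi\abs{y}}\Bigr)dy_j\wedge dy_k,
\end{equation}
and the curvature is $O(R\abs{y}^{-3})$. The group $\pi_1(X)=\Z_2$ is generated by a fibre. Finally, $X$ has no nonzero $L^2$ harmonic forms \cite{Hitchin,HHM}.

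Let $S_0$ be a component of $S_{ab}$, given by $(x_a,x_b,t_{ab})=(c_a,c_b,t_0)$. Put
\[y=\bigl(L(x_a-c_a),\ L(x_b-c_b),\ L^2(t_{ab}-t_0)\bigr).\]
The tubes $\abs{y}<L^2/10$ around the various components are disjoint, and $\abs{y}\simeq\rho$ on them. Using radial parallel transport in the remaining circle bundle, we identify each tube with the product of $S_0$ and a ball. The stabilizer $\Gamma_0$ of $S_0$ acts on this product diagonally, and acts on $y$ by changes of sign. In the notation of \eqref{eqn:split},
\begin{equation}\label{eqn:frames}
f^i=dy_i+O(L),\qquad \eta^i=\eta_0^i+O(\abs{y}),
\end{equation}
where $\eta^i_0$ is the restriction of $\eta^i$ to $S_0$, pulled back to the tube.

\begin{lemma}
\label{lemma:tube}
Over the punctured tube there is a $\Gamma_0$-equivariant isomorphism of $P$ with the pull-back of $\mathcal H^2$, under which $\sigma_{ab}=\iota$ and $e^7=R\,\theta_0+O(\abs{y})$.
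\end{lemma}
\begin{proof}
On the tube, $F=-\frac1\pi\vol_{S^2}+F''$, where $F''$ is smooth across $S_0$, closed and odd. As in Lemma~\ref{lemma:structure}, $\abs{\nabla^l(RF'')}\leq C_lL^{-2l}$. The pull-back of $F''$ to $S_0$ vanishes, because $\sigma_{ab}$ fixes $S_0$. Radial integration therefore gives an equivariant primitive $A$ of $F''$ with $RA=O(\abs{y})$.

The connection $\theta'-\frac12A$ has the same curvature as $\mathcal H$. Over a contractible open subset of $S_0$, the punctured tube is simply connected. So there is an isomorphism $P'\cong\mathcal H$ preserving the connections, unique up to a constant rotation. Since $\sigma_{ab}$ and $\iota$ reverse the fibres, exactly two of these isomorphisms take $\sigma_{ab}$ to $\iota$, and they differ by a half turn. Both induce the same isomorphism $P\cong\mathcal H^2$. By this uniqueness, the latter is globally defined and equivariant.
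\end{proof}

The group $\Gamma_0/\langle\sigma_{ab}\rangle$ acts freely on $S_0$, and acts on $X$ through $\SO(3)$. By Lemma~\ref{lemma:tube}, we can attach the quotient of $S_0\times X$ to $P/\Gamma$ along the tube, in place of the part where $\abs{y}\leq CL^4$. Doing this for each $\Gamma$-orbit of components of $S$, we obtain a closed manifold $M_L$. We extend $\rho$ over the attached cores so that $\rho\simeq L^4$ there.

On the attached piece consider the $\Gtwo$-structure
\[\varphi^{\rm in}=\sum\eta_0^i\wedge\omega_i^X-\eta_0^{123}.\]
Its metric is the product metric of $S_0\times X$. Since $d\eta^i_0=O(1)$, both $d\varphi^{\rm in}$ and $d\Theta(\varphi^{\rm in})$ are $O(1)$. Comparing \eqref{eqn:split}, \eqref{eqn:AH}, \eqref{eqn:frames} and Lemma~\ref{lemma:tube}, we find that on the overlap
\begin{equation}\label{eqn:overlap}
\varphi^{\rm out}-\varphi^{\rm in}=O(L^4/\rho+L).
\end{equation}
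Let $\varphi$ be $\varphi^{\rm in}$ for $\abs{y}\leq L^3$, and $\varphi^{\rm out}$ outside the tubes $\abs{y}\leq2L^3$. In between, interpolate with a standard cut-off function of $\abs{y}/L^3$.

In the rest of the paper $M_L$ has the metric of $\varphi$. All $L^p$ norms are taken with respect to the measure of \emph{total mass one}, which we denote by $m$.

\begin{proposition}
\label{prop:approx}
For small $L$, the form $\varphi$ is a $\Gtwo$-structure on $M_L$ with the following properties.
\begin{enumerate}
\item $\diam M_L\simeq L$, $\vol M_L\simeq L^{12}$, and for $t\geq L^4$
\begin{equation}\label{eqn:measure}
m\{\rho\leq t\}\leq C\min(t^3/L^4,\ t^2/L^2).
\end{equation}
\item $\nabla\varphi=O(1/\rho)$, $\Rm=O(\kappa/\rho^2)$ and $\norm{\Rm}_{L^1}\leq C\abs{\log L}$.
\item The error $E=d\varphi-4\Theta$ satisfies
\[E=O(L/\rho),\qquad dE=O(L/\rho),\qquad \norm{E}_{L^2}\leq CL^{1/2}.\]
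\item $\pi_1(M_L)$ has order at most two, and is generated by a fibre of $P$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part 1 follows from the lengths of the circles, and from $\vol S\simeq L^4$.

On the interpolation region, the right-hand side of \eqref{eqn:overlap} is $O(L)$, and $\kappa\simeq L$. The pointwise bounds in part 2 follow from this, from Lemma~\ref{lemma:structure} and from the curvature decay of $X$. By \eqref{eqn:measure}, each dyadic range of $\rho$ contributes a bounded amount to $\norm{\Rm}_{L^1}$.

For part 3, note that $dE=-4\,d\Theta$. The forms $E$ and $d\Theta$ are $O(1)$ in the inner region, and $O(L^{-2})$ in the interpolation region. These two regions have measure at most $CL^5$. In the outer region both forms are $O(\kappa/\rho)$, by Lemmas~\ref{lemma:algebra} and~\ref{lemma:structure}. There $\kappa\leq CL$, and the range $\rho\simeq t$ contributes at most $C(L^4/t+L^2)$ to $\norm{E}^2_{L^2}$. Summing over dyadic $t\geq L^3$ gives the claim.

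For part 4, the end of $X$ carries $\pi_1(X)$, so by van Kampen's theorem $\pi_1(P/\Gamma)$ surjects onto $\pi_1(M_L)$. The fibre generates a normal subgroup of order at most two in $\pi_1(M_L)$. The quotient by this subgroup is a quotient of $\Lambda=\pi_1(B^\circ/\Gamma)$. As $S$ has codimension three, $\Lambda$ is the group of all lifts of $\Gamma$ to the universal cover of $B$. The involutions in $\Lambda$ that have fixed points become trivial in the quotient, because $\pi_1(X)$ is generated by the fibre.

It remains to see that these involutions generate $\Lambda$. They generate a subgroup that surjects onto $\Gamma$. Products of two lifts of $\sigma_{ab}$ with adjacent fixed sets give deck transformations covering the unit translations in $x_a$ and $x_b$, as well as the unit translation in $t_{ab}$. These generate $\pi_1(B)$.
\end{proof}

\section{A uniform estimate}
\label{sec:estimate}

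Throughout, $\Delta$ is the Hodge Laplacian, which is non-negative. By Proposition~\ref{prop:approx} there is a constant $s>0$ such that, on the ball of radius $s\rho(p)$ in $T_pM_L$, the pull-back by $\exp_p$ of the metric rescaled by $\rho(p)^{-2}$ is uniformly controlled in every $C^l$ norm. Let $\norm{b}_k$ be the supremum over $p$ of the $C^{k,1/2}$ norms of a form $b$ on these rescaled balls, its values being measured with the original metric. Thus $\norm{b}_k$ controls $\rho^l\abs{\nabla^lb}$ for $l\leq k$. The Schauder estimates give
\begin{equation}\label{eqn:schauder}
\norm{b}_2\leq C\left(\norm{\rho^2\Delta b}_0+\sup\abs{b}\right).
\end{equation}
We want to replace $\sup\abs{b}$ by an $L^2$ norm. This requires a Liouville theorem and a barrier.

\begin{lemma}
\label{lemma:liouville}
Let $b$ be a bounded form on $\R^3\times X$ with $\Delta b=0$ and $\abs{b}\leq C\abs{y}^{-1/2}$ along the end of $X$. Then $b=0$. The same holds for $1$-forms on $\R^3\times\tilde X$, where $\tilde X$ is the double cover of $X$.
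\end{lemma}
\begin{proof}
We use \cite[Lemma A.1]{Walpuski}. It states that if $Y$ has bounded geometry and subexponential volume growth, and $D$ is a non-negative, formally self-adjoint, uniformly elliptic second order operator on $Y$ with bounded coefficients, then bounded solutions of $(\Delta_{\R^n}+D)b=0$ are constant along $\R^n$. So the components of $b$ are harmonic forms on $X$, or on $\tilde X$, that tend to zero at infinity.

On a hyperk\"ahler $4$-manifold, the curvature term in the Weitzenb\"ock formula vanishes except on anti-self-dual $2$-forms. By the maximum principle, only such a component $\beta$ can be nonzero. This settles the case of $1$-forms. The form $d^*\beta$ is a harmonic $1$-form that tends to zero, so it vanishes, and $\beta$ is closed.

The refined Kato inequality $\abs{\nabla\abs{\beta}}^2\leq\frac23\abs{\nabla\beta}^2$ of \cite{Seaman} now gives, in the weak sense,
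\[\Delta\abs{\beta}^{1/2}\leq C\abs{\Rm}\abs{\beta}^{1/2}\leq C\abs{y}^{-3}.\]
For large $\abs{y}$ we have $\Delta\abs{y}^{-9/10}\geq c\abs{y}^{-29/10}$. By the maximum principle, $\abs{\beta}\leq C\abs{y}^{-9/5}$. Since $X$ has cubic volume growth, $\beta$ is in $L^2$, and so $\beta=0$.
\end{proof}

\begin{lemma}
\label{lemma:barrier}
Let $0<\delta<1$. There are constants $K,c_0>0$ such that, for small $L$, the region $\Omega=\{KL^4\leq\rho\leq c_0L\}$ carries a function $W_\delta$ with
\[\Delta W_\delta\geq\rho^{-2}\bigl(1+(L^2/\rho)^\delta\bigr),\qquad 0\leq W_\delta\leq C\bigl((L^2/\rho)^\delta+L^{-\delta}\bigr),\]
and with $W_\delta\geq c\,(L^2/\rho)^\delta$ on the inner boundary.
\end{lemma}
\begin{proof}
Let $U$ be equal to $(L^2/\abs{y})^\delta$ for $\abs{y}\leq L^2/20$, cut off so that it vanishes outside the tubes. On Euclidean $\R^3$ we have $\Delta\abs{y}^{-\delta}=\delta(1-\delta)\abs{y}^{-\delta-2}$. On the tubes, our metric differs by $O(L^4/\rho+L)$ from a metric for which functions of $y$ have the Euclidean Laplacian. So for large $K$,
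\[\Delta U\geq c\,\rho^{-2}(L^2/\rho)^\delta\qquad\text{on }\Omega\cap\{\abs{y}\leq L^2/20\}.\]
On the rest of the support of $U$ we have $\abs{\Delta U}\leq CL^{-4}$.

Next, smooth the distance $r_{ab}$ invariantly where it exceeds $L/10$, and put
\[h_{ab}=(1+r_{ab}^2/L^4)^{\delta/2},\qquad H=CL^{-\delta}-\sum h_{ab}\geq0.\]
In the outer region the projection to $T^4$ is a Riemannian submersion with minimal fibres. For $r_{ab}\leq L/10$, setting $v=r_{ab}/L^2$, we compute
\[-\Delta h_{ab}=\delta L^{-4}(1+v^2)^{\delta/2-2}(2+\delta v^2)\geq c\,L^{-2\delta}(r_{ab}+L^2)^{\delta-2}.\]
For $r_{ab}\geq L/10$ we have $\abs{\Delta h_{ab}}\leq CL^{-2-\delta}$. If $c_0$ is small, the term with the smallest $r_{ab}$ dominates these errors on $\Omega$. Since $\min r_{ab}+L^2\simeq\rho+L^2$, we get $\Delta H\geq c(\rho+L^2)^{-2}$ in the outer part of $\Omega$.

Where $\abs{y}\leq2L^3$ we have $\abs{\Delta H}\leq CL^{-2}/\rho$, which is negligible compared with $\Delta U$. So $W_\delta=C_1(U+C_2H)$ has the required properties, for large constants $C_1,C_2$.
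\end{proof}

\begin{proposition}
\label{prop:estimate}
For small $L$, every form $b$ on $M_L$ satisfies
\begin{equation}\label{eqn:estimate}
\norm{b}_2\leq C\left(L^{-1/4}\norm{\rho^2\Delta b}_0+\norm{b}_{L^2}\right).
\end{equation}
The same holds for $1$-forms on the universal cover $\tilde M_L$.
\end{proposition}
\begin{proof}
By \eqref{eqn:schauder} it suffices to bound $\sup\abs{b}$. If no such bound holds, there is a sequence $L\to0$ and forms $b$ with
\[\sup\abs{b}=1,\qquad \norm{\rho^2\Delta b}_0=o(L^{1/4}),\qquad \norm{b}_{L^2}=o(1).\]
By \eqref{eqn:schauder}, $\norm{b}_2$ is bounded. Choose $K$ and $c_0$ so that Lemma~\ref{lemma:barrier} holds for both $\delta=\frac18$ and $\delta=\frac12$.

On $\{\rho\geq c_0L\}$ we have $\abs{\nabla b}\leq C/L$. For each fixed $\epsilon>0$, the balls of radius $\epsilon L$ centred in this set have measure bounded below. Hence $b\to0$ uniformly there.

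On $\Omega$, the Weitzenb\"ock formula and Kato's inequality give
\[\Delta\abs{b}\leq\abs{\Delta b}+C\abs{\Rm}\leq\bigl(o(L^{1/4})+C\kappa\bigr)\rho^{-2}.\]
On the other hand,
\[\Delta(LW_{1/2})\geq\bigl(L+(L^4/\rho)^{1/2}\bigr)\rho^{-2}\geq c\,\kappa\rho^{-2},\]
and $LW_{1/2}\geq c$ on the inner boundary of $\Omega$. Also $W_{1/8}\leq CL^{-1/4}$. The maximum principle on $\Omega$ yields
\[\abs{b}\leq o(1)+o(L^{1/4})\,W_{1/8}+CL\,W_{1/2}\leq o(1)+C(L^4/\rho)^{1/2}.\]

So $\abs{b}$ attains its maximum at a point where $\rho\leq CL^4$. Lift $b$ to $S_0\times X$ near this point and rescale distances by $R^{-1}$. The injectivity radius of $S_0$ is at least $cL^2$, so the rescaled spaces converge to $\R^3\times X$. A subsequence of the forms converges to a nonzero harmonic form, bounded by $C\abs{y}^{-1/2}$. This contradicts Lemma~\ref{lemma:liouville}. On $\tilde M_L$ the argument is the same, with $\tilde X$ in place of $X$ if the cover is nontrivial.
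\end{proof}

\section{Small eigenvalues}
\label{sec:spectrum}

On a closed $7$-manifold, $*d$ is a formally self-adjoint operator on $3$-forms. It vanishes on closed forms. The coexact forms have a basis of eigenforms of $*d$, on which $\Delta=(*d)^2$.

\begin{proposition}
\label{prop:spectrum}
As $L\to0$, the first eigenvalue of $\Delta$ on $1$-forms of $\tilde M_L$ tends to infinity. For small $L$, the operator $*d$ on $3$-forms of $M_L$ has no eigenvalue in $[-5,-3]$.
\end{proposition}
\begin{proof}
Let $b$ be an eigenform of $\Delta$, of either kind, with $\norm{b}_{L^2}=1$ and with eigenvalue bounded as $L\to0$. We first show that $b$ is close to a form with constant coefficients.

Since $\rho\leq CL$, the first term on the right of \eqref{eqn:estimate} can be absorbed, and so $\norm{b}_2\leq C$. The Weitzenb\"ock formula gives
\[\norm{\nabla b}_{L^2}^2\leq C+C\norm{\Rm}_{L^1}\leq C\abs{\log L}.\]
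Let $\chi$ be a cut-off function that vanishes for $\abs{y}\leq2L^3$ and equals $1$ outside the tubes $\abs{y}\leq4L^3$. By \eqref{eqn:measure},
\[m\{\chi\neq1\}\leq CL^5,\qquad\norm{d\chi}_{L^2}^2\leq CL^{-1},\qquad \norm{d\chi}_{L^1}\leq CL^2.\]

Lift $\chi b$ to $P$. In the case of a nontrivial cover $\tilde M_L$, lift it instead to the induced double cover of $P$; by Proposition~\ref{prop:approx}, this is a circle bundle with fibres twice as long. Write $\chi b=\sum b_Je^J$. By Lemma~\ref{lemma:structure}, $\abs{\nabla e^J}\leq C(1+\kappa/\rho)$, and we have seen that $\norm{\chi\kappa/\rho}_{L^2}\leq CL^{1/2}$. Hence
\[\norm{db_J}_{L^2}\leq CL^{-1/2}.\]

Now average $b_J$ over the circle fibres, then over the fibres of $B\to T^4$, and then over $T^4$. The first two operations commute with horizontal derivatives, so they do not increase $\norm{db_J}_{L^2}$. All the tori involved have diameter at most $CL$. By the Poincar\'e inequality on flat tori, $b_J$ is within $CL^{1/2}$ of its mean value in $L^2$. The mean values define a $G$-invariant element $b_0\in\Lambda^*\R^7$, and
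\[\norm{b-\chi b_0}_{L^2}\leq CL^{1/2}.\]
In particular $\abs{b_0}\to1$. For $1$-forms this contradicts Lemma~\ref{lemma:algebra}.

Suppose that $b$ is a $3$-form with $*db=\lambda b$ and $\lambda\in[-5,-3]$. For any $G$-invariant $\phi\in\Lambda^3\R^7$ of norm one, Lemma~\ref{lemma:structure} gives
\[\norm{*d(\chi\phi)-\chi\,{*d_0\phi}}_{L^1}\leq C\norm{d\chi}_{L^1}+C\norm{\chi\kappa/\rho}_{L^1}\leq CL^{1/2}.\]
Since $b$ is uniformly bounded, the identity $\lambda\langle b,\chi\phi\rangle_{L^2}=\langle b,*d(\chi\phi)\rangle_{L^2}$ implies
\[\abs{\langle b_0,\,*d_0\phi-\lambda\phi\rangle}\leq CL^{1/2}.\]
By Lemma~\ref{lemma:algebra}, $*d_0-\lambda$ is invertible on invariant $3$-forms, uniformly for $\lambda\in[-5,-3]$. Thus $b_0\to0$, a contradiction.
\end{proof}

It follows that $\mathcal D=*d+4$ is invertible on $L^2$, with inverse of norm at most one. We also need H\"older bounds.

\begin{lemma}
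\label{lemma:inverse}
For small $L$ and every $3$-form $h$ on $M_L$,
\[\norm{\mathcal D^{-1}h}_2\leq CL^{-1/4}\norm{h}_2.\]
Moreover $\norm{\mathcal D^{-1}{*E}}_2\leq CL^{1/2}$.
\end{lemma}
\begin{proof}
Let $b=\mathcal D^{-1}h$. Then $d^*b=\frac14d^*h$ and $*db=h-4b$, so
\[\Delta b=\tfrac14dd^*h+*dh-4h+16b.\]
By elliptic regularity, $b$ is of class $C^{2,1/2}$ if $h$ is. Apply \eqref{eqn:estimate} and absorb the term $16b$:
\[\norm{b}_2\leq CL^{-1/4}\norm{\rho^2\left(\tfrac14dd^*h+*dh-4h\right)}_0+C\norm{h}_{L^2}.\]
This gives the first inequality. For $h=*E$ we have $d^*h=\pm{*dE}$. By Proposition~\ref{prop:approx}, the first term on the right is then at most $CL^{3/4}$, and the second is at most $CL^{1/2}$.
\end{proof}

\section{Nearly parallel structures}
\label{sec:solution}

We first solve the equation up to terms that can be removed afterwards. The idea of discarding the last two terms of \eqref{eqn:derivative} is taken from Joyce's treatment of the torsion-free case \cite[Section 10.3]{Joyce}.

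\begin{proposition}
\label{prop:solution}
For small $L$, the manifold $M_L$ has a smooth nearly parallel $\Gtwo$-structure $\hat\varphi$ with $\norm{\hat\varphi-\varphi}_2\leq CL^{1/2}$.
\end{proposition}
\begin{proof}
For a small $3$-form $a$, define $Q(a)$ by
\[(1-f(a))\,\Theta(\varphi+a)-\gamma(a)\wedge(\varphi+a)=\Theta-{*a}+Q(a).\]
By \eqref{eqn:derivative}, $Q$ is a smooth pointwise map that vanishes to second order at $a=0$. Hence, for small $a$ and $a'$,
\[\norm{Q(a)-Q(a')}_2\leq C\left(\norm{a}_2+\norm{a'}_2\right)\norm{a-a'}_2.\]
Consider the equation
\begin{equation}\label{eqn:modified}
d(\varphi+a)=4(1-f(a))\,\Theta(\varphi+a)-4\gamma(a)\wedge(\varphi+a).
\end{equation}
It reads $da+4\,{*a}=-E+4Q(a)$, that is,
\[a=-\mathcal D^{-1}{*E}+4\,\mathcal D^{-1}{*Q(a)}.\]
By Lemma~\ref{lemma:inverse}, the right-hand side preserves a ball $\norm{a}_2\leq CL^{1/2}$, and has Lipschitz constant at most $CL^{1/4}$ there. So there is a solution in this ball.

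Differentiating the equation gives $d({*a}-Q(a))=d\Theta$. Together with the equation for $da$, this is a first order quasilinear system whose symbol is close to that of $d\oplus d^*$, and hence injective. Therefore $a$ is smooth.

Set $\hat\varphi=(1-f(a))^3(\varphi+a)$ and $\hat\Theta=\Theta(\hat\varphi)=(1-f(a))^4\Theta(\varphi+a)$. Then \eqref{eqn:modified} becomes
\[d\hat\varphi=4\hat\Theta+3\tau\wedge\hat\varphi,\qquad \tau=d\log(1-f(a))-\tfrac43\gamma(a).\]
It remains to show that $\tau=0$.

The form $\vartheta=\frac14d(\varphi+a)=\Theta-{*a}+Q(a)$ is closed, and $\sup\vert\hat\Theta-\vartheta\vert\leq CL^{1/2}$. By Proposition~\ref{prop:spectrum} and Hodge theory, we can write $\tau=\tau'+\tau''$, with $\tau'$ closed and $\norm{\tau''}_{L^2}\leq o(1)\norm{d\tau}_{L^2}$. Stokes' theorem gives $\int\tau'\wedge d\tau\wedge\vartheta=0$, so
\[\int\tau\wedge d\tau\wedge\hat\Theta=\int\tau\wedge d\tau\wedge(\hat\Theta-\vartheta)+\int\tau''\wedge d\tau\wedge\vartheta.\]
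The metrics of $\varphi$ and $\hat\varphi$ are uniformly equivalent. Applying both identities of Lemma~\ref{lemma:tau} to $\hat\varphi$, we obtain
\[\norm{\tau}^2_{L^2}\leq o(1)\norm{\tau}_{L^2}\norm{d\tau}_{L^2}+o(1)\norm{d\tau}_{L^2}^2\leq o(1)\norm{\tau}^2_{L^2}.\]
Hence $\tau=0$ for small $L$.
\end{proof}

Passing to the universal cover, we arrive at our main result.

\begin{theorem}
\label{thm:main}
For every sufficiently small $L>0$ there is a closed, simply connected $7$-manifold $\tilde M_L$ with a nearly parallel $\Gtwo$-structure, whose metric $g$ satisfies
\[\Ric=6g,\qquad \diam(\tilde M_L,g)\simeq L,\qquad \vol(\tilde M_L,g)\simeq L^{12}.\]
The first nonzero eigenvalue of the Laplacian on functions is at least $cL^{-2}$. The isometry group is finite, and the cone over $\tilde M_L$ has holonomy equal to $\Spin(7)$.
\end{theorem}
\begin{proof}
Lift $\hat\varphi$ to the universal cover of $M_L$, which has degree at most two. The metric is Einstein with $\Ric=6g$ by \cite{FKMS}. It is uniformly equivalent to the metric of $\varphi$, so the diameter and volume are given by Proposition~\ref{prop:approx}. The eigenvalue bound follows from the estimate $\lambda_1\geq c\,\diam^{-2}$ of Li and Yau \cite{LiYau}, valid when $\Ric\geq0$.

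Let $\xi$ be the $1$-form dual to a Killing field of $g$. It is coclosed, and $\Delta_g\xi=12\xi$, so $\int\abs{d\xi}^2=12\int\abs{\xi}^2$. Since $\tilde M_L$ is simply connected, $\xi$ has the least $L^2(g)$ norm among the $1$-forms with differential $d\xi$. Proposition~\ref{prop:spectrum} then gives $\norm{\xi}_{L^2}\leq o(1)\norm{d\xi}_{L^2}$. Hence $\xi=0$, and the isometry group is finite.

If the holonomy of the cone were a proper subgroup of $\Spin(7)$, then $\tilde M_L$ would be Sasaki--Einstein \cite{Bar}, and its Reeb field would be a nonzero Killing field.
\end{proof}

\begin{remark}
The Freund--Rubin solution $\mathrm{AdS}_4\times\tilde M_L$ is supersymmetric, and the radius of its first factor does not depend on $L$. The Kaluza--Klein length $\lambda_1^{-1/2}$ tends to zero, so these solutions are scale separated. Riemannian products of copies of $\tilde M_L$ show that the diameter bound also fails in every dimension divisible by seven. Our argument says nothing about other dimensions.
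\end{remark}

\end{document}
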